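\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\BPP}{\mathrm{BPP}}
\newcommand{\EXP}{\mathrm{EXP}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\DTIME}{\mathrm{DTIME}}
\newcommand{\Kt}{\mathrm{Kt}}
\newcommand{\Kte}{\mathrm{Kt}_{\mathrm{end}}}
\newcommand{\Ktp}{\mathrm{Kt}_{\mathrm{print}}}
\newcommand{\MKtP}{\mathrm{MKtP}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title{Exponential Time from Random Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that computing Levin's $\Kt$ complexity is complete for EXP
under deterministic polynomial-time Turing reductions. Here $\Kt$ is
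taken in its bitwise form, in which a program for $x$ outputs $x_i$ on
input $i\le|x|$. The result holds for every efficient universal machine,
and also for the set of strings with $\Kt(x)\ge|x|^{1/q}$ when $q$ is a
large constant. Earlier reductions from EXP needed advice or
nondeterminism. The main step is a deterministic construction of strings
of high $\Kt$ complexity from an oracle for $\Kt$, which does not use
symmetry of information. It tolerates an additive error of
$(\log|x|)/256$. On the other hand, we give an oracle relative to which
an error of $O(\log|x|)$ makes the problem easy. Relative to this oracle
and for a suitable universal machine, Levin's original form of $\Kt$, in
which the program prints all of $x$, is exactly computable in polynomial
time.
\end{abstract}

\section{Introduction}

Can a complexity class be described as what a polynomial-time machine
decides when it is told which strings are random? For the undecidable
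set $R_K$ of Kolmogorov random strings, Allender et al.~\cite{ABKMR}
proved $\PSPACE\subseteq\P^{R_K}$, and Hirahara~\cite{Hir} raised the
lower bound to $\EXP^{\NP}$. Buhrman, Fortnow, Kouck\'y and
Loff~\cite{BFKL} showed that non-adaptive queries suffice for $\BPP$,
and asked whether inclusions of this kind are characterizations. One
difficulty is that the power of $R_K$ depends on the universal
machine~\cite{ABK}. Milovanov~\cite{Mil1,Mil2} has shown that the halting
problem is in $\P^{R_K}$ for some universal machines and not for others.

Levin's measure $\Kt$~\cite{Lev} charges a program for its length and for
the logarithm of its running time. It is computable in exponential time,
so there is an obvious class for it to characterize. Allender et
al.~\cite{ABKMR} showed that the $\Kt$-random strings are complete for
$\EXP$ under $\P/\mathrm{poly}$ reductions and under $\NP$ reductions.
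Completeness under ordinary polynomial-time reductions has remained open.
So has the much weaker statement that $\Kt$ is not computable in
polynomial time (see~\cite{GNO}). The known lower bounds include one
against $\P$-uniform $\mathrm{ACC}^0$, due to Hirahara~\cite{Hir}, and
one against linear time, due to Brandt~\cite{Bra}. There were also
reasons to doubt completeness. Buhrman and Mayordomo~\cite{BM} proved
that the strings that are random for a fixed exponential time bound are
not Turing-complete for $\EXP$. Ren and Santhanam~\cite{RS} found an
oracle relative to which $\Kt$ can be approximated within a factor
$2+\epsilon$ in polynomial time.

We prove completeness for the bitwise form of the measure. Let
$\MKtP=\{(x,\theta)\mid\Kt(x)\le\theta\}$. Then, for every efficient
universal machine,
\[
\P^{\MKtP}=\EXP .
\]
The set $\MKtP$ is not truth-table complete for $\EXP$. It is thus a
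natural set that separates the two notions of completeness, which
Watanabe~\cite{Wat} separated by diagonalization.

The form of the definition matters. We ask that a program output the bit
$x_i$ on input $i$, for each $i\le|x|$, and we ask nothing else. Bitwise
access was brought into this subject by Allender~\cite{All}. The
definition in~\cite{ABKMR} is bitwise, but also makes the program mark
the end of $x$. Levin's definition, which is the one used
in~\cite{Bra}, makes it print all of $x$. The three measures agree within
$O(\log|x|)$, and the completeness results of~\cite{ABKMR} apply equally
to all of them. Our proof works below this precision. For the end-marked
measure it gives completeness only when the input may contain
unspecified bits, and for the printing measure it gives nothing. We show
that for the printing measure its main step is false relative to an
oracle, for a suitable universal machine.

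That step is to find a string of high complexity. With oracle $R_K$ one
does this greedily, since symmetry of information ensures that a random
string has a random extension~\cite{ABKMR,BFNV}. This tool is not
available for $\Kt$. Instead we maintain a string $W$ that is deep in the
spirit of Bennett~\cite{Ben}: all its nearly optimal programs are slow,
and therefore short. Such a string has few cheap extensions, and the
oracle lets us list them. (Searching a thin tree of simple strings goes
back to Loveland~\cite{Lov} and Chaitin~\cite{Cha}.) One of the
extensions is a string that defeats still more programs than $W$ does.
Its different positions diagonalize against different programs, so it is
cheaper than some of the programs that it defeats.

We cannot tell which extension this is, and following all of them would
take exponential time. So we search a second time, for one cheap string
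that contains \emph{every} candidate. The table of outputs of all short
programs is such a string, and any other will serve as well. An averaging
argument keeps the losses in this process from accumulating, so it can be
repeated polynomially often.

In brief, we prove the following.
\begin{itemize}
\item A deterministic polynomial-time machine with oracle $\MKtP$ can
  construct, from $1^n$, a string of complexity greater than $n$
  (Theorem~\ref{t-construct}).
\item $\MKtP$ is Turing-complete for $\EXP$. So are the set
  $\{x\mid\Kt(x)\ge|x|^{1/q}\}$ for large $q$, and every exponential-time
  approximation of $\Kt$ within $(\log|x|)/256$
  (Theorem~\ref{t-main} and Corollary~\ref{c-sets}).
\item No fixed polynomial number of rounds of queries is enough
  (Proposition~\ref{p-rounds}).
\item For some oracle and efficient universal machine, the printing
  measure is computable exactly in polynomial time, and so $\Kt$ can be
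  approximated within $O(\log|x|)$ (Theorem~\ref{t-oracle}).
\end{itemize}

\section{Preliminaries}

Machines are multitape Turing machines, integers are written in binary,
and logarithms are to base two. A machine $U$ is an \emph{efficient
universal machine} if there is a constant $a$ with the following
property. For every machine $M$ there is a constant $c_M$, and for every
$d$ there is a $d'$ with $|d'|\le|d|+c_M$, such that whenever $M(d,y)$
halts in $t$ steps, $U(d',y)$ gives the same output within
$c_M\,t\,(|d|+|y|+\log t+2)^a$ steps. The usual universal machine with
$O(t\log t)$ simulation time is an example. We fix an arbitrary efficient
$U$.

\begin{definition}
A pair $(d,\tau)\in\{0,1\}^*\times\mathbb N$ is a \emph{description} of
$x=x_1\cdots x_n$ if, for every $1\le i\le n$, $U(d,i)$ outputs $x_i$
within $2^\tau$ steps. Its \emph{cost} is $|d|+\tau$, and $\Kt(x)$ is the
least cost of a description of $x$.
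\end{definition}

Let $S(d,\tau)$ be the infinite sequence whose $i$th bit is $U(d,i)$ if
that computation outputs a bit within $2^\tau$ steps, and is $0$
otherwise. We use three immediate facts. A description of $x$ describes
every prefix of $x$. If $(d,\tau)$ describes $x$, then $x$ is a prefix of
$S(d,t)$ for every $t\ge\tau$. A given $d$ occurs in descriptions of at
most one string of each length.

We have $\Kt(x)\le|x|+O(\log|x|)$. Trying descriptions in order of cost
computes $\Kt(x)$ in time $2^{\Kt(x)}|x|^{O(1)}$, so $\MKtP\in\EXP$.

The measure $\Kte$ is defined like $\Kt$, except that $U(d,n+1)$ must
also output an end symbol within $2^\tau$ steps. The measure $\Ktp(x)$ is
the least value of $|d|+\lceil\log t\rceil$ such that $U$, given $d$ and
an empty second argument, prints $x$ and halts in $t$ steps. Both are
within $O(\log|x|)$ of $\Kt(x)$, as the length of $x$ costs $O(\log|x|)$
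bits and running through all positions multiplies the time by
$|x|^{O(1)}$.

The next lemma accounts for the overhead in our descriptions.

\begin{lemma}\label{l-overhead}
For every machine $M$ and integer $e$ there is a constant $c$ such that
the following holds for all $k\ge2$. Suppose that $|p|$, $t$, $\log|x|$
and the natural numbers $r_1,\dots,r_e$ are at most $k^e$. Suppose that
$M(p,r_1,\dots,r_e,i)$ outputs $x_i$ within $2^tk^e$ steps for every
$i\le|x|$. Then $\Kt(x)\le|p|+t+c\log k$. The same holds for $\Kte$ if
$M$ also marks the end of $x$ within this time.
\end{lemma}

\begin{proof}
Place self-delimiting codes for $r_1,\dots,r_e$ in front of $p$. This
adds $O(\log k)$ bits. Decoding them and simulating $M$ on $U$ takes
$2^tk^{O(1)}$ steps.
\end{proof}

We will need only approximate answers from the oracle, and only for
strings that are much longer than the threshold.

\begin{definition}
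Let $\gamma$ be a positive integer. A set $A$ of pairs is a
\emph{$\gamma$-estimator} if, for all sufficiently large $\theta$ and all
$x$ with $\theta^{100\gamma}\le|x|\le\theta^{128\gamma}$,
\[
\Kt(x)\le\theta\ \Longrightarrow\ (x,\theta)\in A\ \Longrightarrow\
\Kt(x)\le\theta+\tfrac1{128}\log|x| .
\]
\end{definition}

In particular, $\MKtP$ is a $\gamma$-estimator for every $\gamma$.
Throughout, \emph{Turing-complete} refers to deterministic
polynomial-time Turing reductions.

\section{Constructing strings of high complexity}\label{s-construct}

Here we show how an estimator yields strings of high complexity. We begin
with the diagonal strings. An \emph{array of order $B$} is a string of
length $2^{4B}$, regarded as $2^B$ consecutive \emph{rows} of length
$2^{3B}$, numbered from $0$.

\begin{lemma}\label{l-diagonal}
For all integers $t\ge6$ and $B$ with $\log(2t)\le B\le t$ there is a
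string $w(t,B)$ of length $2^{3B}$ with the following properties.
\begin{enumerate}
\item[(a)] One fixed machine computes the $i$th bit of $w(t,B)$ from
  $t,B,i$ in time $2^tt^{O(1)}$.
\item[(b)] If an array $V$ of order $B$ has $w(t,B)$ as a row, then $V$
  has no description $(d,\tau)$ with $\tau\le t$ and cost at most $t+B$.
  In particular, $\Kt(V)>t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma\in\{0,1\}^B$ let
\[
D_\sigma=\{(d,\tau)\mid \tau\le t,\ |d|+\tau\le t+B,\
\sigma\text{ is a prefix of }d0^B\}.
\]
These sets partition the pairs mentioned in (b). For a fixed $\tau$, the
set $D_\sigma$ has at most $B+1$ pairs with $|d|\le B$ and fewer than
$2^{t-\tau+1}$ pairs with $|d|>B$. Hence
\begin{equation}\label{e-work}
|D_\sigma|\le\sum_{(d,\tau)\in D_\sigma}2^\tau\le(t+1)(B+3)2^t<2^{2t}.
\end{equation}

Divide each row into $2^{2B}$ blocks of length $2^B$, indexed by the
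pairs $(r,\sigma)$ with $0\le r<2^B$ and $\sigma\in\{0,1\}^B$. Let
$I(r,\sigma)$ be the set of positions in the array occupied by the first
$2t$ bits of block $(r,\sigma)$ of row $r$. By \eqref{e-work}, some
string of length $2t$ differs from the restriction of $S(d,\tau)$ to
$I(r,\sigma)$ for every $(d,\tau)\in D_\sigma$. Let block $(r,\sigma)$ of
$w(t,B)$ be the least such string, followed by zeros.

To compute one bit we need only one set $D_\sigma$. We list its
restrictions, sort them, and find the first missing string. By
\eqref{e-work} this takes time $2^tt^{O(1)}$, which proves (a). If row
$r$ of $V$ is $w(t,B)$ and $(d,\tau)\in D_\sigma$, then $V$ differs from
$S(d,\tau)$ on $I(r,\sigma)$. This proves (b).
\end{proof}

In the rest of the section Lemma~\ref{l-overhead} is applied to a fixed
finite collection of machines, with a fixed $e$. These machines receive
quantities such as $t$ and $B$ as arguments, and they depend neither on
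$\gamma$ nor on the oracle. Let $\gamma_0$ be a positive integer that
bounds the resulting constants $c$. Fix $\gamma\ge\gamma_0$ and a
$\gamma$-estimator $A$. Choose $k_0$ so large that the guarantee on $A$
holds for $\theta\ge k_0$ and that, for all $k\ge k_0$,
\begin{equation}\label{e-large}
30\lceil\gamma\log2k\rceil\le k,\qquad
(2k)^{100\gamma}\le k^{120\gamma},\qquad
2^{120\lceil\gamma\log2k\rceil+1}\le k^{128\gamma}.
\end{equation}

\begin{definition}
An \emph{anchor} of \emph{level} $k\ge k_0$ is a triple $(W,k,g)$, where
$g$ is an integer with $\gamma\log k\le g\le\lceil\gamma\log2k\rceil$ and
$W$ is an array of order $B=30g$, such that
\begin{enumerate}
\item[(A1)] $\Kt(W)\le k+5g$;
\item[(A2)] every description $(d,\tau)$ of $W$ of cost at most $k+B$ has
  $\tau>k$.
\end{enumerate}
\end{definition}

For the next three lemmas fix an anchor $(W,k,g)$, and put
\[
g'=\lceil\gamma\log2k\rceil,\qquad B'=30g'.
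\]
Then $B\le B'\le k$, and $w(t,B')$ is defined for $k\le t\le2k$. The
overhead $c\log k$ in Lemma~\ref{l-overhead} is at most $g$. Every query
$(x,\theta)$ that we make will have $k\le\theta\le k+B\le2k$ and
$2^{4B}\le|x|\le2^{4B'+1}$. By \eqref{e-large}, the guarantee on $A$
applies to such a query, and $\frac1{128}\log|x|\le g$. Thus
\begin{equation}\label{e-oracle}
\Kt(x)\le\theta\ \Longrightarrow\ (x,\theta)\in A\ \Longrightarrow\
\Kt(x)\le\theta+g .
\end{equation}

We first list the cheap extensions of $W$.

\begin{lemma}\label{l-search}
Let $k\le\theta\le k+B-g$ and $1\le m\le2^{4B'}$. Given the anchor,
$\theta$ and $m$, and with oracle $A$, we can compute in time polynomial
in $k$ a set $\Ext(\theta,m)\subseteq\{0,1\}^m$ such that, for all $v$ of
length $m$,
\[
\Kt(Wv)\le\theta\ \Longrightarrow\ v\in\Ext(\theta,m)\ \Longrightarrow\
\Kt(Wv)\le\theta+g .
\]
\end{lemma}

\begin{proof}
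Start with the empty string. In each of $m$ rounds, extend every
surviving string by $0$ and by $1$, and keep those results $u$ for which
$(Wu,\theta)\in A$. Both implications follow from \eqref{e-oracle},
because $\Kt$ does not increase on passing to a prefix.

If $u$ survives a round, then $Wu$ has a description $(d,\tau)$ of cost at
most $k+B$. This pair also describes $W$, so $|d|<B$ by (A2). Hence fewer
than $2^B$ strings survive each round. Both $2^B$ and $2^{4B'}$ are
polynomial in $k$.
\end{proof}

For $k+5g\le\theta\le k+B$, let $\lambda(\theta)$ be the least $|d|$ among
the descriptions $(d,\tau)$ of $W$ of cost at most $\theta$, and let
$T(\theta)=\theta-\lambda(\theta)$. Thus $2^{T(\theta)}$ is the most time
that a program for $W$ can afford at cost $\theta$. By (A1) and (A2) we
have $\lambda(\theta)<5g$, so
\begin{equation}\label{e-T}
\theta-5g<T(\theta)\le\theta .
\end{equation}
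The function $T$ is used only in the analysis. Our algorithm will not
know it.

Let $d_0,d_1,\dots$ be all binary strings, ordered by length and then
lexicographically. Let $Z(t)$ be the array of order $B'$ whose row $r$
consists of bits $2^{4B}+1,\dots,2^{4B}+2^{3B'}$ of $S(d_r,t)$. This array
depends on $W$ only through its length.

\begin{lemma}\label{l-table}
Let $k+5g\le\theta\le k+B$ and $t=T(\theta)$.
\begin{enumerate}
\item[(a)] $\Kt(Z(t))\le t+g$.
\item[(b)] $\Kt(Wv)\le\theta+g$ if $v=w(t,B')$, if $v=Z(t)$, or if
  $|v|\le k$ and $v$ has a description $(p,\tau)$ with $|p|\le\log k$ and
  $\tau\le k$.
\item[(c)] If $|v|=2^{3B'}$ and $\Kt(Wv)\le\theta$, then $v$ is a row of
  $Z(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A bit of $Z(t)$ is computed from $t,B,B'$ and its position by one
simulation of $U$ for $2^t$ steps. So (a) follows from
Lemma~\ref{l-overhead}.

For (b), take a description $(d,t)$ of $W$ with
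$|d|=\lambda(\theta)=\theta-t$. On a position $i\le2^{4B}$, run $U(d,i)$.
On a later position, compute bit $i-2^{4B}$ of $v$. In each of the three
cases this takes time $2^tk^{O(1)}$ and needs, besides $d$, a fixed number
of integers of size at most $2k$. In the third case we pass $p$ as the
integer with binary expansion $1p$, and use $t>k$. Lemma~\ref{l-overhead}
gives $\Kt(Wv)\le|d|+t+g=\theta+g$.

For (c), let $(d,\tau)$ describe $Wv$ at cost at most $\theta$. It also
describes $W$, so $\lambda(\theta)\le|d|<B$. It follows that $\tau\le t$
and that $d=d_r$ for some $r<2^{B'}$. Then $Wv$ is a prefix of $S(d_r,t)$,
and $v$ is row $r$ of $Z(t)$.
\end{proof}

The following lemma is the heart of the paper. Its point is that the
constant $5$ in (A1) is restored after each step.

\begin{lemma}\label{l-step}
Given an anchor $(W,k,g)$, and with oracle $A$, we can compute in time
polynomial in $k$ an anchor $(W',k',g')$ with $k<k'\le2k$.
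\end{lemma}

\begin{proof}
For $1\le j\le11$ let $\theta_j=k+5g+2gj$. The algorithm is as follows.
\begin{enumerate}
\item Compute $L_j=\Ext(\theta_j+g,\,2^{3B'})$ for $1\le j\le10$, and
  $\mathcal V=\Ext(\theta_{11}+g,\,2^{4B'})$.
\item For each $V\in\mathcal V$, find the least integer $\kappa(V)$ in
  $[k,k+B]$ with $(V,\kappa(V))\in A$. Discard $V$ if there is none.
\item For $1\le j\le10$, consider the remaining arrays that have every
  member of $L_j$ as a row. Let $V_j$ be one with least $\kappa$, and put
  $m_j=\kappa(V_j)$.
\item Find $j\in\{2,\dots,10\}$ with $m_j-m_{j-1}\le3g$. Output $W'=V_j$,
  $k'=m_{j-1}-g$ and $g'$.
\end{enumerate}
Since $\theta_{11}+g=k+28g\le k+B-g$, Lemma~\ref{l-search} applies in
step~1, and the running time is polynomial in $k$. Write
$t_j=T(\theta_j)$. By \eqref{e-T},
\begin{equation}\label{e-tj}
k+2gj<t_j\le k+2gj+5g .
\end{equation}

\emph{Step 3 succeeds.} Every $v\in L_j$ has
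$\Kt(Wv)\le\theta_j+2g=\theta_{j+1}$. By Lemma~\ref{l-table}(c), it is a
row of $Z(t_{j+1})$. This array lies in $\mathcal V$ by
Lemma~\ref{l-table}(b). By Lemma~\ref{l-table}(a) its complexity is at
most $t_{j+1}+g$, a number in $[k,k+B]$. So it is not discarded, $V_j$
exists, and $m_j\le t_{j+1}+g$.

On the other hand, $w(t_j,B')\in L_j$ by Lemma~\ref{l-table}(b). So
$w(t_j,B')$ is a row of $V_j$, whichever array was chosen.
Lemma~\ref{l-diagonal} and \eqref{e-oracle} give
$t_j<\Kt(V_j)\le m_j+g$. Altogether,
\begin{equation}\label{e-mj}
t_j-g<m_j\le t_{j+1}+g\qquad(1\le j\le10).
\end{equation}

\emph{Step 4 succeeds.} By \eqref{e-mj} and \eqref{e-tj},
\[
m_{10}-m_1<t_{11}-t_1+2g<(k+27g)-(k+2g)+2g=27g .
\]
So one of the nine differences $m_j-m_{j-1}$ is less than $3g$.

\emph{The output is an anchor.} Applying \eqref{e-mj} to $j-1$ and using
\eqref{e-tj}, we get
\[
k<t_{j-1}-2g<k'\le t_j\le2k .
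\]
Hence $\gamma\log k'\le g'\le\lceil\gamma\log2k'\rceil$. Property (A1)
holds because
\[
\Kt(W')\le m_j+g\le m_{j-1}+4g=k'+5g\le k'+5g' .
\]
Finally, $W'$ has the row $w(t_j,B')$. A description of $W'$ of cost at
most $k'+B'\le t_j+B'$ therefore has $\tau>t_j\ge k'$, by
Lemma~\ref{l-diagonal}. This is (A2).
\end{proof}

Iterating the lemma gives the result of this section.

\begin{theorem}\label{t-construct}
Let $A$ be a $\gamma$-estimator with $\gamma\ge\gamma_0$. There is a
deterministic polynomial-time machine with oracle $A$ that on input $1^n$
outputs
\begin{enumerate}
\item[(a)] a string $W$ with $\Kt(W)>n$, and
\item[(b)] a list that includes every nonempty string of length at most
  $n$ having a description $(p,\tau)$ with $|p|\le\log n$ and
  $\tau\le n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g_0=\lceil\gamma\log2k_0\rceil$, and let $W_0$ be the array all of
whose rows are $w(k_0,30g_0)$. By Lemmas~\ref{l-overhead}
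and~\ref{l-diagonal}, $(W_0,k_0,g_0)$ is an anchor. It is a finite object,
which we build into the machine. Apply Lemma~\ref{l-step} until the anchor
$(W,k,g)$ has $k\ge n$. This takes at most $n$ applications, and all
levels are at most $\max(k_0,2n)$.

By (A2), $\Kt(W)>k\ge n$. By Lemma~\ref{l-table}(b) with $\theta=k+5g$,
every string $v$ as in (b) has $\Kt(Wv)\le k+6g$. So we output $W$ and the
union of the sets $\Ext(k+6g,m)$ for $1\le m\le n$.
\end{proof}

A string computed from $1^n$ in polynomial time without an oracle has
complexity $O(\log n)$. So part (a) already shows that $A\notin\P$.

\section{$\EXP$ Turing reduces to $\MKtP$}

The list in Theorem~\ref{t-construct}(b) can be made to contain any
polynomial-size advice that is computable in exponential time. We now
show that suitable advice exists, and that wrong entries on the list do no
harm. We use two known results. The first is the generator of Nisan and
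Wigderson~\cite{NW} and of Babai, Fortnow, Nisan and
Wigderson~\cite{BFNW}, in the form for arbitrary tests due to Klivans and
van Melkebeek~\cite{KvM}.

\begin{theorem}[\cite{NW,BFNW,KvM}]\label{t-generator}
There are a constant $e$ and an algorithm $G$ with the following
properties for all large $r$. Given the truth table of
$f:\{0,1\}^r\to\{0,1\}$, an integer $m$ with $r\le m\le2^r$, and a seed
$z\in\{0,1\}^{r^e}$, the algorithm outputs $G(f,m,z)\in\{0,1\}^m$ in time
$2^{r^{O(1)}}$. If $D\subseteq\{0,1\}^m$ contains $G(f,m,z)$ for all $z$,
and $|D|\le2^m/2$, then $f$ has a circuit of size at most $m^e$ with
oracle gates for $D$.
\end{theorem}

The second is the existence of instance checkers for $\EXP$.

\begin{theorem}[\cite{BFL}; see \cite{TV}]\label{t-checker}
There are a many-one complete set $L$ for $\EXP$ and a probabilistic
polynomial-time oracle machine $C$, with outputs in
$\{0,1,\mathrm{fail}\}$, such that for every $x$ the following hold. With
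oracle $L$, the machine outputs $L(x)$ with probability $1$. With any
oracle, it outputs $1-L(x)$ with probability at most $1/4$.
\end{theorem}

The next lemma is the argument of~\cite{ABKMR}, applied to an estimator.

\begin{lemma}\label{l-circuits}
If $A$ is a $\gamma$-estimator, then every $L\in\EXP$ has
polynomial-size circuits with oracle gates for $A$.
\end{lemma}

\begin{proof}
Let $f$ be the restriction of $L$ to a large length $r$. The string
$G(f,m,z)$ is computable from $r,m,z$ in time $2^{r^{O(1)}}$. So there is
an integer $b\ge1$, depending only on $L$, such that its complexity is at
most $\theta=r^b$ for all $z$ and all $r\le m\le2^r$. Take
$m=\theta^{100\gamma}$ and $D=\{x\in\{0,1\}^m\mid(x,\theta)\in A\}$. Then
$D$ contains every $G(f,m,z)$. Its members have complexity at most
$\theta+\log m$, so $|D|\le2m\,2^\theta\le2^m/2$. Now apply
Theorem~\ref{t-generator}.
\end{proof}

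\begin{theorem}\label{t-main}
If $A\in\EXP$ is a $\gamma$-estimator with $\gamma\ge\gamma_0$, then
$\P^A=\EXP$. In particular, $\P^{\MKtP}=\EXP$.
\end{theorem}

\begin{proof}
Clearly $\P^A\subseteq\EXP$. Let $L$ and $C$ be as in
Theorem~\ref{t-checker}. We show that $L\in\P^A$. Using a checker to
remove advice is an idea of Trevisan and Vadhan~\cite{TV}. Here the coins
of the checker will come from the list as well.

Let $q=n^{O(1)}$ bound the running time of $C$ on inputs of length $n$. By
Lemma~\ref{l-circuits}, a string of some fixed polynomial length $s$
encodes $A$-oracle circuits that decide $L$ on all lengths up to $q$. Call
such a string \emph{correct}. Every $\alpha\in\{0,1\}^s$ defines a set
$L_\alpha$ in this way, which we take to be empty if $\alpha$ is
malformed. Given $\alpha$ and oracle $A$, membership in $L_\alpha$ is
decidable in polynomial time.

Consider sequences $\rho=(\rho_1,\dots,\rho_{s+n})$ of $q$-bit coin
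strings. Call $\rho$ \emph{sound} if, for every $x\in\{0,1\}^n$ and every
$\alpha\in\{0,1\}^s$, there is an $i$ with
$C^{L_\alpha}(x;\rho_i)\ne1-L(x)$. A random sequence is unsound with
probability at most $2^{s+n}4^{-(s+n)}<1$, so sound sequences exist.

Since $A$ and $L$ are in $\EXP$, exhaustive search finds the least correct
string $\alpha^*$ and the least sound sequence $\rho^*$ from $n$ in time
$2^{n^{O(1)}}$. Both therefore have descriptions $(p,\tau)$ with
$|p|\le\log n+O(1)$ and $\tau=n^{O(1)}$. For a suitable constant $b$ and
all $n\ge2$, both are on the list that Theorem~\ref{t-construct}(b)
produces from $1^{n^b}$.

On input $x$ of length $n\ge2$, proceed as follows.
\begin{enumerate}
\item Compute this list.
\item For each listed $\alpha$ of length $s$, run
  $C^{L_\alpha}(x;\rho_i)$ for every listed $\rho$ of length $q(s+n)$ and
  every $i$.
\item Take the first $\alpha$ for which all these runs output the same
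  bit, and output that bit.
\end{enumerate}
With $\alpha^*$ every run outputs $L(x)$, whatever its coins, so step~3
finds some $\alpha$. For this $\alpha$, one of the runs that use $\rho^*$
does not output $1-L(x)$. The common bit is therefore $L(x)$.
\end{proof}

\begin{corollary}
$\P^{\MKtP}=\BPP^{\MKtP}=\NP^{\MKtP}$, and
$\MKtP\notin\DTIME(2^{n^\epsilon})$ for some $\epsilon>0$. With oracle
$\MKtP$ one can find in deterministic polynomial time an optimal
description of a given string and, from $1^n$, a string $x$ of length $n$
with $\Kt(x)\ge n$.
\end{corollary}

\begin{proof}
The three classes lie between $\P^{\MKtP}$ and $\EXP$. For the lower
bound, reduce a fixed set in $\EXP\setminus\DTIME(2^n)$ to $\MKtP$. A
string $x$ as required exists because fewer than $2^n$ programs are
shorter than $n$. Both search problems thus have solutions of polynomial
length, and the bits of the least solution are computable in $\EXP$.
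\end{proof}

Several other problems give rise to estimators. The first is a set of
random strings in the usual sense, with no threshold in the input.

\begin{corollary}\label{c-sets}
Each of the following is Turing-complete for $\EXP$.
\begin{enumerate}
\item[(a)] The set $R_q=\{x\mid\Kt(x)\ge|x|^{1/q}\}$, for every
  sufficiently large integer $q$.
\item[(b)] Every integer-valued function $F$ that is computable in
  exponential time and satisfies $|F(x)-\Kt(x)|\le(\log|x|)/256$ for all
  long $x$.
\item[(c)] The set of pairs $(\pi,\theta)$, with $\pi\in\{0,1,?\}^*$, such
  that the question marks in $\pi$ can be filled in to give a string $y$
  with $\Kte(y)\le\theta$.
\end{enumerate}
\end{corollary}

\begin{proof}
All three are computable in exponential time. By Theorem~\ref{t-main}, it
suffices to reduce to each of them some $\gamma$-estimator with
$\gamma\ge\gamma_0$. We reject all pairs with $\theta>|x|$, since they lie
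outside the guarantee.

(a) Let $q\le\theta\le h\le2\theta$ and $1\le|x|\le h^{q-1}$. Shifting
positions turns a description of $x$ into one of $0^{h^q}x$, and
conversely. For descriptions of cost at most $2\theta$,
Lemma~\ref{l-overhead} bounds the added cost by $c\log\theta$. Here $c$ is
a positive integer that does not depend on $q$, since $h$ and $q$ are
passed as arguments. Put
\[
\gamma=\max(\gamma_0,3c),\qquad h=\theta+\lceil c\log\theta\rceil,
\]
and let $q>128\gamma$. Accept $(x,\theta)$ if $0^{h^q}x\notin R_q$.

Suppose that $\theta$ is large and
$\theta^{100\gamma}\le|x|\le\theta^{128\gamma}$. The length of $0^{h^q}x$
lies in $(h^q,(h+1)^q]$, so we accept exactly when $\Kt(0^{h^q}x)\le h$.
This holds if $\Kt(x)\le\theta$, and it implies
\[
\Kt(x)\le\theta+2c\log\theta+1\le\theta+\tfrac1{128}\log|x| .
\]

(b) Accept $(x,\theta)$ if $F(x)\le\theta+(\log|x|)/256$.

(c) Let $\nu=\lceil\log|x|\rceil$, and pad $x$ with question marks to a
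pattern $\pi$ of length $2^\nu$. Suppose that $\nu\le\theta$, as is the
case for large $\theta$ in the range of the guarantee. If $(d,\tau)$
describes $x$ at cost at most $\theta$, then the first $2^\nu$ bits of
$S(d,\tau)$ form a completion $y$ of $\pi$. Passing $\tau$ and $\nu$ as
arguments in Lemma~\ref{l-overhead} gives
$\Kte(y)\le\theta+c\log\theta$ for a fixed integer $c$. Conversely, every
completion has $\Kte(y)\ge\Kt(x)$. So the query
$(\pi,\theta+\lceil c\log\theta\rceil)$ defines a $\gamma$-estimator for
$\gamma=\max(\gamma_0,3c)$.
\end{proof}

We turn to the limits of these results. Our reduction is highly adaptive,
and it has to be. The following proposition iterates an observation
of~\cite{ABKMR}: the non-adaptive queries made on a unary input have
logarithmic complexity.

\begin{proposition}\label{p-rounds}
For every constant $b$, some set in $\EXP$ has no deterministic
polynomial-time reduction to $\MKtP$ that uses at most $n^b$ rounds of
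parallel queries. In particular, $\MKtP$ is not truth-table complete for
$\EXP$.
\end{proposition}

\begin{proof}
Run such a reduction on $1^n$. Let $K_j$ be the largest complexity of a
string queried in the first $j$ rounds, with $K_0=0$. Each $K_j$ is
polynomial in $n$. The answers in these rounds can be computed in time
$2^{K_j}n^{O(1)}$. A string queried in the next round is determined by
$n$, $j$ and its index, so Lemma~\ref{l-overhead} gives
$K_{j+1}\le K_j+O(\log n)$. The whole computation can therefore be
simulated in time $2^{O(n^b\log n)}$. By diagonalization, $\EXP$ contains
a tally set that cannot be decided in time $O(2^{n^{b+1}})$.
\end{proof}

Section~\ref{s-construct} uses $U$ only through simulation, so it remains
valid when all machines are given an oracle. The next theorem shows that
no proof of this kind can establish Theorem~\ref{t-construct} for $\Ktp$
and all efficient machines. It also shows that no such proof can replace
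$\frac1{128}$ by an arbitrarily large constant. It sharpens the factor
$2+\epsilon$ of Ren and Santhanam~\cite{RS}, who also treat a variant in
which programs need not halt. Like them, we build the oracle by running
programs in order of cost.

For oracle machines we require the simulation in the definition of
efficiency to hold for all oracles. The query tape is erased after each
query, so a query of length $m$ takes at least $m$ steps.

\begin{theorem}\label{t-oracle}
There are an efficient universal oracle machine $U$ and an oracle $X$ such
that $\Ktp^X$ is computable in polynomial time relative to $X$.
Consequently, $\Kt^X(x)$ can be approximated within $O(\log|x|)$ in
polynomial time relative to $X$.
\end{theorem}

\begin{proof}
Let $V$ be an efficient universal oracle machine, let
$h(t)=t\lceil\log(t+2)\rceil^4$, and let $b\ge1$ be an integer to be
chosen. The constants $c_0,c_1,c_2\ge1$ below do not depend on $b$.

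\emph{The machine.} The \emph{ordinary} programs of $U$ have the form
$1^bd$. On such a program $U$ simulates $V$ on $d$. If $V$ halts after $t$
steps, then $U$ gives the same output, but it idles so as to use at least
$h(t)$ steps. This makes $U$ efficient and universal. For every oracle,
each $x$ is printed by an ordinary program of cost at most $c_0(|x|+b)$.
Put $\ell(x)=\lceil\log(c_0(|x|+b))\rceil+1$.

We reserve three disjoint, easily decoded families of oracle strings.
\begin{itemize}
\item \emph{Answer cells} $(x,j)$ for $1\le j\le\ell$, where
  $\ell=\ell(x)$. They will hold $\Ktp^X(x)$ in binary.
\item \emph{Pointer cells} $(\ell,p,j)$ for $\ell\ge1$, $|p|\le2^\ell$ and
  $0\le j\le6\ell$.
\item \emph{Data cells} $(\ell,p,u,j)$ for $\ell\ge1$, $|p|\le2^\ell$,
  $|u|=6\ell$ and $1\le j\le2^\ell$.
\end{itemize}
Answer cells and pointer cells are padded to a length that is at least
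$2^{3\ell}$ and is $O(2^{3\ell})$. Data cells have length $O(2^\ell)$.

The \emph{lookup} programs of $U$ have the form $0\bar\ell p$, where
$\bar\ell$ is a self-delimiting code of length $2\log\ell+O(1)$ and
$|p|\le2^\ell$. Such a program reads the pointer cell $(\ell,p,0)$, and
loops if it holds $0$. Otherwise it reads $u$ from the other pointer cells
of $(\ell,p)$, reads a string $x10\cdots0$ from the data cells of
$(\ell,p,u)$, and prints $x$. This takes time $O(\ell2^{3\ell})$. The cost
is thus at most
\[
|p|+\log M_\ell+c_1,\qquad\text{where }M_\ell=\ell^32^{3\ell}.
\]
All other programs loop.

\emph{Counting queries.} Give step $t$ of the computation of $V$ on $d$,
with empty second argument, the \emph{weight}
$b+|d|+\lceil\log h(t)\rceil$. If $1^bd$ halts, its cost is at least the
weight of each of these steps. When $|d|=k-b-i$, the steps of weight at
most $k$ satisfy $h(t)\le2^i$. There are none unless $i\ge1$, and then
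there are $O(2^i/i^4)$ of them. They can include a query of length at
least $2^{3\ell}$ only if $i\ge3\ell$. Summing over $d$ and $i$, we find
that for every oracle the steps of weight at most $k$ make
\begin{equation}\label{e-count}
\begin{split}
&\text{at most }c_22^{k-b}\text{ queries in all, and}\\
&\text{at most }c_22^{k-b}/M_\ell\text{ queries of length at least }
2^{3\ell}.
\end{split}
\end{equation}
Choose $b$ so that $c_22^{-b}\le2^{-c_1}/8$.

\emph{The oracle.} Execute all steps in order of weight, breaking ties in
favour of smaller $t$. There are finitely many steps of each weight. Once
a value of $X$ is defined it is never changed. When a step queries an
undefined string that is not an answer cell, set that string to $0$.

Suppose that a step of weight $k$ is the first to query an answer cell of
$x$, and let $\ell=\ell(x)$. Let $\kappa$ be the least cost of an ordinary
program that has already printed $x$ and halted, with $\kappa=\infty$ if
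there is none. If $\kappa\le k$, write $\kappa$ in the answer cells of
$x$. Otherwise \emph{plant} $x$: set previously undefined pointer and data
cells so that one lookup program with parameter $\ell$ prints $x$ at cost
at most $k$. Then write the cost of that program in the answer cells of
$x$.

We check that planting is possible. Every ordinary program of cost less
than $k$ has already finished, so $\kappa>k$ implies
$k\le c_0(|x|+b)<2^\ell$. Let $Q=2^{k-c_1}/M_\ell$. By \eqref{e-count}, at
most $Q/8$ queries of length at least $2^{3\ell}$ have been made. The
present query is one of them, so $Q\ge8$. There are more than $Q/2$
strings $p$ of length $\lfloor\log Q\rfloor\le k$, and a lookup with any
of them costs at most $k$.

A pointer cell of $(\ell,p)$ becomes defined only by a query to it, or by
a planting caused by a query to an answer cell with the same $\ell$.
Either query has length at least $2^{3\ell}$ and accounts for one $p$. So
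more than $Q/4$ of our strings $p$ have all their pointer cells undefined.
They give more than $2^{6\ell}Q/4\ge2^{k-c_1}/4$ pairs $(p,u)$, none of
which has been used in a planting with this $\ell$. By \eqref{e-count}, at
most $2^{k-c_1}/8$ of these pairs have had a data cell queried. We plant
$x$ at any other pair.

\emph{Correctness.} Set every string that remains undefined to $0$. As $V$
is universal, every answer cell is queried at some step, so every $x$
receives a value. A lookup program prints $x$ only if it was used to plant
$x$, and $x$ is planted at most once. When the value for $x$ was written,
it was the least cost of any program then known to print $x$, and it was
at most $k$. Any ordinary program that finishes later has cost at least
$k$. So the value equals $\Ktp^X(x)$. Reading it takes time
$O(\ell2^{3\ell})$, which is polynomial in $|x|$.
\end{proof}

\section{Open Problems}

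For the bitwise measure, the sets that reduce to the random strings are
exactly those in $\EXP$. It remains open whether computing $\Ktp$, or
computing $\Kte$ on fully specified strings, is Turing-complete for
$\EXP$. By Theorem~\ref{t-oracle}, for $\Ktp$ even a superpolynomial lower
bound must either fail to relativize or use special features of the
universal machine.

Corollary~\ref{c-sets} needs a large $q$, because a diagonal string must
have many more positions than its complexity. Can one take $q=1$? Also, is
there an analogue of Theorem~\ref{t-main} for the space-bounded measure
$\mathrm{KS}$? Its random strings were shown in~\cite{ABKMR} to be
complete for $\PSPACE$ under zero-error probabilistic reductions.

\end{document}
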